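\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,theorem}
\title{A sublinear very ampleness bound for varieties with large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theorembodyfont{\rmfamily}
\newtheorem{defi}[prop]{Definition}
\newenvironment{prv}{\paragraph{Proof}}{\hfill$\square$\par\medskip}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Q}{\mathbb Q}
\newcommand{\tX}{\tilde X}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth complex projective $n$-fold with large fundamental group.
Let $L$ be an ample line bundle and $\tau\ge 0$ an integer such that $\tau L-K_X$ is nef and $3(\tau+1)\le n$.

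We prove that $K_X+mL$ is very ample for $m>8\sqrt{(\tau+1)n}$.
This gives Fujita's very ampleness conjecture for $(X,L)$ when $n\ge 64(\tau+1)$.
In particular the conjecture holds for the canonical polarization of every aspherical canonically polarized manifold of dimension at least $128$.
\end{abstract}

By a theorem of Lefschetz, the cube of an ample line bundle on an abelian variety is very ample, whatever the dimension.
For an ample line bundle $L$ on an arbitrary smooth projective $n$-fold $X$, Fujita \cite{Fu} conjectured that $K_X+mL$ is free for $m\ge n+1$ and very ample for $m\ge n+2$.
Projective space shows that these values cannot be lowered.

For freeness, a quadratic bound is due to Angehrn and Siu \cite{AS}. A linear bound was recently obtained by Han \cite{Han}, and a proof of the conjectured bound is announced in \cite{OAI}.
Very ampleness is known for surfaces \cite{Re} and is open from dimension three on.
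Demailly \cite{D2} and Siu \cite{Siu} gave effective bounds for $2K_X+mL$.
When $K_X$ is ample, the freeness conjecture and Castelnuovo--Mumford regularity make $mK_X$ very ample for $m\ge (n+1)(n+2)+2$, whereas Fujita predicts $m\ge n+3$.

Following Koll\'ar \cite{Ko}, one says that $X$ has {\em large fundamental group} if its universal covering contains no compact analytic subset of positive dimension.
Examples are aspherical projective manifolds, K\"ahler hyperbolic manifolds \cite{Gr}, manifolds with Stein universal covering, and submanifolds of any of these.
Does Fujita's very ampleness conjecture hold for such varieties? Do they even satisfy a bound which grows more slowly than the dimension?

Under the weaker assumption of generic largeness, Koll\'ar \cite{Ko} and Takayama \cite{Ta} proved non-vanishing theorems with constants independent of $n$.
Koll\'ar also proved the birationality of pluricanonical maps with an exponential bound.
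G.~and L.~F.~Di Cerbo \cite{DD} made Seshadri constants arbitrarily large on finite coverings when the algebraic fundamental group is large.
Analogues of Lefschetz's theorem on \'etale quotients of abelian varieties are studied in \cite{CI}.
For the whole class and on $X$ itself, I know of no published very ampleness bound better than the general ones.

A line bundle $M$ is {\em $k$-jet ample} if $H^0(X,M)\to\bigoplus_i M\otimes O_X/\fm_{x_i}^{k_i}$ is onto whenever the points $x_i$ are distinct and $\sum k_i=k+1$.
For $k=0$ this means free, and for $k=1$ very ample.

\begin{theo}\label{main}
Let $X$ be a smooth complex projective variety of dimension $n$ with large fundamental group.
Let $L$ be an ample line bundle and $\tau\ge0$ an integer such that $\tau L-K_X$ is nef and $3(\tau+1)\le n$.

Then $K_X+mL+P$ is $k$-jet ample for every nef line bundle $P$ and every integer
$$m>4(k+1)\sqrt{(\tau+1)\,n}.$$
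\end{theo}

\begin{coro}\label{cor}
Let $X$ be a smooth complex projective variety of dimension $n\ge 6$ with large fundamental group, and let $L$ be ample.
\begin{enumerate}
\item If $\tau L-K_X$ is nef for an integer $\tau\ge 0$ with $64(\tau+1)\le n$, then $K_X+mL$ is very ample for all $m\ge n+2$.
\item The bundle $m(K_X+L)$ is very ample for $m>8\sqrt{2n}+1$. So is $mK_X$ if $K_X$ is ample.
\item The Seshadri constant of $K_X+L$ is at least $1/(4\sqrt{2n})$ at every point. So is that of $K_X$ if $K_X$ is ample.
\end{enumerate}
\end{coro}

The proof cuts $X$ down to a given point through a chain of log canonical centres. It combines two estimates.

The first one, in Section 2, says that a $d$-dimensional log canonical centre $Z$ of a $\Q$-divisor of class $tL$ satisfies $L^d\cdot Z\ge d!/(t+\tau+1)^d$.
It comes from the integrality of an $L^2$ index on the universal covering, as do the non-vanishing theorems of \cite{Ko} and \cite{Ta}.
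The factor $d!$ is the one found in the Severi inequalities of Barja \cite{Ba} and Zhang \cite{Zh} for varieties of maximal Albanese dimension.

The second one, in Section 3, holds on any smooth projective variety. It bounds the costs of the successive cuts in terms of the degrees of the centres, with no loss from their singularities.
It uses the specialization argument of \cite{AS} and keeps track of a local discrepancy as in \cite{He}.
The cuts are made with the basis type divisors of \cite{FO}, and we borrow from \cite{AZ} the use of bases compatible with two filtrations.
This estimate alone gives a linear bound for freeness, which is not new \cite{Han}, \cite{OAI}. We do not use the results of those two papers.

Together the two estimates isolate any point at a cost of order $\sqrt{(\tau+1)n}$.
Jets are then produced by Poincar\'e series of products of $L^2$ sections, a device taken from \cite{Gr} and \cite{Ko}.

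Some condition on $\tau$ is needed for a sublinear bound.
Let $C$ be a curve of gonality greater than $n$ and $p\in C$.
The symmetric product $X=C^{(n)}$ embeds in the Jacobian, so its fundamental group is large.
For the ample divisor $L=p+C^{(n-1)}$ one has $H^0(K_X+nL)=\Lambda^nH^0(K_C+np)$, and the point $np$ is a base point of $K_X+nL$.

Theorem \ref{main} does not settle Fujita's very ampleness conjecture in small dimension or for large $\tau$, even for large fundamental groups. I do not know whether $\sqrt n$ can be replaced by a constant.

\section{$\Q$-ideals and log canonical centres}

\subsection{$\Q$-ideals of given cost}

\paragraph{}
In this section and in Section 3, $X$ is any smooth complex projective $n$-fold and $L$ is ample. Subvarieties are irreducible. Valuations are divisorial, and $A(v)$ is the log discrepancy of $v$ with respect to $X$.

A {\em $\Q$-ideal} is a finite formal product $\fd=\prod\fb_j^{c_j}$ of non-zero ideal sheaves, with $c_j\in\Q_{\ge0}$.
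We put $v(\fd)=\sum c_jv(\fb_j)$ and write $\cJ(\fd)$ for the multiplier ideal \cite{La}.
We say that $\fd$ is {\em lc at $y$} if $v(\fd)\le A(v)$ for every valuation whose centre contains $y$.
We say that $\fd$ has {\em cost $\le t$} if there are positive integers $k_j$ such that every $\fb_j\otimes O_X(k_jL)$ is globally generated and $\sum c_jk_j\le t$.

\begin{defi}
A subvariety $Z\subsetneq X$ is a {\em centre of cost $t$} if there are a $\Q$-ideal $\fd$ of cost $\le t$, lc at the generic point of $Z$, and a valuation $v$ with centre $Z$ such that $v(\fd)=A(v)$.
By convention $X$ is a centre of cost $0$.
\end{defi}

We use two standard facts.

First, consider an algebraic family of $\Q$-ideals with fixed exponents, together with an algebraic family of points. The set of parameters at which the $\Q$-ideal is not lc at the point is Zariski closed (\cite{DK}; \cite{La}, 9.5.D). Moreover, log canonical thresholds take finitely many values in an algebraic family, since the parameter space has a finite stratification with simultaneous log resolutions.

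The second fact is the summation formula, in the form proved in \cite{JM}:
$$\cJ\big(\fd\cdot(\fa+\fb)^c\big)=\sum_{0\le\mu\le c}\cJ\big(\fd\cdot\fa^{c-\mu}\cdot\fb^{\mu}\big).$$

\subsection{Two perturbation lemmas}

\begin{lem}\label{free}
Let $\fd$ be a $\Q$-ideal and $v$ a valuation with centre $Z$ such that $v(\fd)\ge A(v)$.
Let $y\in Z$, let $\fa$ be a non-zero ideal near $y$ and let $c\in\Q_{\ge0}$.
If $\fd\cdot\fa^c$ is not lc at $y$, then neither is $\fd\cdot(\fa+I_Z)^c$.
\end{lem}

\begin{prv}
Suppose that $\fd\cdot(\fa+I_Z)^c$ is lc at $y$, and let $\epsilon>0$ be small and rational.
Its power $1-\epsilon$ has trivial multiplier ideal at $y$.
By the summation formula there is $\mu\ge0$ such that $\cJ(\fd^{1-\epsilon}\cdot\fa^{(1-\epsilon)c-\mu}\cdot I_Z^\mu)$ is trivial at $y$.
Testing with $v$ gives $\mu\,v(I_Z)\le\epsilon A(v)$, so $\mu\to0$ with $\epsilon$.
In the limit, $\fd\cdot\fa^c$ is lc at $y$.
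\end{prv}

The next lemma is a form of the usual tie-breaking.

\begin{lem}\label{tie}
Let $Z\subsetneq X$ be a centre of cost $t$ and let $t'>t$.
There are $\Q$-ideals $\fd_1,\fd_2$ of cost $\le t'$ such that $\cJ(\fd_1)$ is trivial at the generic point of $Z$ and $\cJ(\fd_2)=\cJ(\fd_1)\cap I_Z$.
\end{lem}

\begin{prv}
Take $\fd$ and $v$ as in the definition, and a small rational $\epsilon>0$.
Let $\eta>0$ be the largest number such that $\fd^{1-\epsilon}\cdot I_Z^\eta$ is lc at the generic point of $Z$.
Then $\eta\le\epsilon A(v)/v(I_Z)$, so $\eta$ is small.

Fix a log resolution of $\fd$ and $I_Z$. Finitely many of its prime divisors have image strictly contained in $Z$.
Choose an effective divisor $H$ on $X$ which contains these images but not $Z$.
Blow up further over $H$ so as to resolve $H$ as well.
On the resulting model $Y$, every prime divisor with image strictly contained in $Z$ maps into $H$.

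Put $\fd_2=\fd^{1-\epsilon}\cdot I_Z^\eta\cdot O_X(-H)^\delta$ with $\delta>0$ small and rational.
For a prime divisor $E\subset Y$ let $e_E={\rm ord}_E(\fd_2)-{\rm ord}_E(K_{Y/X})$.
Then $\cJ(\fd_2)$ is defined by the conditions ${\rm ord}_E f\ge\lfloor e_E\rfloor$.
We choose $\delta$ so that $e_E\notin\mathbb Z$ whenever the image of $E$ is strictly contained in $Z$.

Define $\fd_1$ by slightly decreasing $\eta$ in $\fd_2$.
This changes $\lfloor e_E\rfloor$ only for divisors with image equal to $Z$.
For these divisors $e_E\le1$, with equality at least once.
They impose the condition $f\in I_Z$ for $\fd_2$, and no condition for $\fd_1$.
Divisors whose image strictly contains $Z$ impose no condition, because $\fd$ is lc at the generic point of $Z$.
\end{prv}

\section{$L^2$ sections on the universal covering}

\subsection{The $L^2$ index of an adjoint system}

\paragraph{}
In this section $X$ has large fundamental group $\Gamma$, and $\tau L-K_X$ is nef for an integer $\tau\ge0$. We put $\kappa=\tau+1$.

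Let $\pi:\tX\to X$ be the universal covering and $\omega$ the pull-back of a K\"ahler form.
For a line bundle $M$ and an ideal $J$ on $X$, let $H^0_2(M\otimes J)$ be the Hilbert space of holomorphic sections of $\pi^*(M\otimes J)$ that are square integrable for smooth metrics pulled back from $X$.
By the Cauchy estimates, such a section is bounded and tends to zero at infinity together with its derivatives. Its jets of a given order along a fibre of $\pi$ are square summable.

The following statement combines Atiyah's index theorem \cite{At} with Nadel vanishing on $X$ and on $\tX$. See \cite{E1}, \cite{E2}, \cite{CD} and \cite{Ta}.

\begin{prop}\label{index}
If $\fd$ has cost $\le t$ and $M-K_X-tL$ is ample, then
$$\dim_\Gamma H^0_2(M\otimes\cJ(\fd))=h^0(X,M\otimes\cJ(\fd)).$$
\end{prop}

We shall also measure random subspaces.
Let $\Gamma$ act by translation on $\Omega=[0,1]^\Gamma$, with the product probability measure.
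A measurable $\Gamma$-equivariant field over $\Omega$ of closed subspaces of a Hilbert $\Gamma$-module is a Hilbert module over the finite von Neumann algebra $L^\infty(\Omega)\rtimes\Gamma$. It therefore has a dimension.
A constant field has its $\Gamma$-dimension.
If $\Sigma\subset\Gamma$ is an equivariant random subset, the dimension of $\ell^2(\Sigma)$ is the {\em density} ${\rm Prob}(1\in\Sigma)$.

This dimension is monotone and additive. It is continuous along decreasing sequences of finite dimension.
For a bounded equivariant map, the dimension of the source is the sum of those of the kernel and of the closure of the image (\cite{Lu}, Section 1.1).

\subsection{Interpolation}

\begin{lem}\label{weight}
Let $S\subset\tX$ be finite and let $\epsilon,N>0$.
There is a compactly supported function $\psi\le0$ on $\tX$, smooth outside a finite set, such that $dd^c\psi\ge-\epsilon\omega$ and $\psi\le N\log|z-p|^2+O(1)$ near each $p\in S$.
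\end{lem}

\begin{prv}
Let $B$ be a multiple of $L$ so large that $H^0_2(B)$ generates $\pi^*B$. It exists by the $L^2$ estimates for $\bar\partial$.
The Bergman function $b=\sum|s_i|^2$ of $H^0_2(B)$ is smooth, positive and $\Gamma$-invariant.

Let $b_0$ be the Bergman function of the subspace of sections vanishing to order $r$ along $S$.
This subspace has finite codimension, so $b-b_0$ tends to zero at infinity together with its derivatives.
The zero set of $b_0$ is thus a compact analytic set. It is finite because $\Gamma$ is large.

The function $\psi_0=\log(b_0/b)\le 0$ satisfies $dd^c\psi_0\ge-C\omega$ with $C$ independent of $r$, and it tends to zero at infinity in the $C^2$ norm.
Finite sums of translates of a partition of unity give cut-off functions $\chi$ with uniformly bounded derivatives.
If $\chi=1$ on a large enough compact set, then $dd^c(\chi\psi_0)\ge-(C+1)\omega$.
Take $\psi=\epsilon\chi\psi_0/(C+1)$ with $r\ge N(C+1)/\epsilon$.
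\end{prv}

\begin{lem}\label{interp}
Let $\fd$ have cost $\le t$ and let $M-K_X-tL$ be ample. Let $s\ge1$.
\begin{enumerate}
\item Let $S\subset\tX$ be a finite set at which $\pi^*\cJ(\fd)$ is trivial. Then $H^0_2(M\otimes\cJ(\fd))$ realizes arbitrary jets of order $<s$ along $S$.
\item Let $z\in X$. There is $R$ with the following property. Let $\Sigma\subset\pi^{-1}(z)$ have mutual distances $>R$, and let $p\in\Sigma$. Then any jet of order $<s$ at $p$ is realized by an element of $H^0_2(K_X+L)$ which vanishes to order $s$ on $\Sigma\setminus\{p\}$.
\item If $x$ is an isolated point of the zero set of $\cJ(\fd)$, the restriction $H^0_2(M)\to\ell^2(\pi^{-1}(x))$ is onto.
\end{enumerate}
\end{lem}

\begin{prv}
The generators of the factors of $\fd$ define a singular metric $h$ on $M-K_X$. It has multiplier ideal $\cJ(\fd)$ and dominates a smooth metric. The curvature of $\pi^*h$ is $\ge2\epsilon\omega$ for some $\epsilon>0$.

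For (1), take $\psi$ as in Lemma \ref{weight} with $N=n+s$.
Cut off local holomorphic sections having the required jets, to get a smooth section $\sigma$ supported in small balls around $S$.
We can arrange that $\pi^*\cJ(\fd)$ is trivial on these balls and that $\bar\partial\sigma$ vanishes near the poles of $\psi$.
Since $\tX$ is complete K\"ahler, \cite{D1} gives a solution of $\bar\partial u=\bar\partial\sigma$ which is $L^2$ for $e^{-\psi}\pi^*h$.
It vanishes to order $s$ along $S$, and $\sigma-u$ is the required section.

For (2), take $\fd$ trivial and $M=K_X+L$. Construct $\psi$ for one point of $\pi^{-1}(z)$.
For large $R$ its translates to the points of $\Sigma$ have disjoint supports. Use their sum as a weight in the same argument.

For (3), cut off the given $\ell^2$ values in small balls around $\pi^{-1}(x)$ and solve with the metric $\pi^*h$ alone.
The solution is holomorphic near $\pi^{-1}(x)$ and vanishes there.
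\end{prv}

\subsection{The degree of a centre}

\begin{prop}\label{degree}
If $Z$ is a centre of cost $t$ and of dimension $d\ge1$, then
$$L^d\cdot Z\ge\frac{d!}{(t+\kappa)^d}.$$
\end{prop}

\begin{prv}
Put $M=(\lfloor t\rfloor+\kappa)L$ and $M_\ell=\ell M+K_X+L$ for $\ell\ge1$.
Apply Lemma \ref{tie} with $t<t'<\lfloor t\rfloor+1$, and put $J_i=\cJ(\fd_i)$. If $Z=X$, take $J_1=O_X$ and $J_2=0$.
For $N=M$ or $N=M_\ell$, the class $N-K_X-t'L$ is ample. By Proposition \ref{index}, the integer
$$\rho(N)=h^0(X,N\otimes J_1)-h^0(X,N\otimes J_2)$$
is the $\Gamma$-codimension of $H^0_2(N\otimes J_2)$ in $H^0_2(N\otimes J_1)$.
Since $J_2=J_1\cap I_Z$, we have $\rho(N)\le h^0(Z,N)$.

Fix a smooth point $z$ of $Z$ at which $J_1$ is trivial.
By Lemma \ref{interp}(1), some element of $H^0_2(M\otimes J_1)$ is non-zero at a point over $z$.
Hence $\rho(M)>0$, that is $\rho(M)\ge1$.
It is enough to prove
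\begin{equation}\label{growth}
\rho(M_\ell)\ge\ell^d\rho(M).
\end{equation}
Indeed, letting $\ell\to\infty$ then gives $M^d\cdot Z\ge d!$.

Fix $\ell$, and let $R$ be given by Lemma \ref{interp}(2) for $s=d\ell$.
Identify $\pi^{-1}(z)$ with $\Gamma$, so that a point of $\Omega$ attaches a label to each point of this fibre.
Let $\Sigma$ be the set of points whose label exceeds all other labels within distance $R$.
This is an equivariant random set with mutual distances $>R$.

Every irreducible component of $\pi^{-1}(Z)$ is non-compact, so it contains infinitely many points over $z$.
Among them one finds infinitely many with disjoint $R$-balls. These belong to $\Sigma$ independently, with the same positive probability.
Thus $\Sigma$ almost surely meets every component of $\pi^{-1}(Z)$.

Choose coordinates on $Z$ at $z$ and local frames of $L$ and $K_X$, and lift them to $\tX$.
Order $\mathbb N^d$ by degree and then lexicographically, and let $\alpha^+$ be the successor of $\alpha$.
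Let $F_\alpha(N)\subset H^0_2(N\otimes J_1)$ be the random subspace of sections whose restriction to $\pi^{-1}(Z)$ has zero Taylor coefficients of index $<\alpha$ at every point of $\Sigma$.
Almost surely $\bigcap_\alpha F_\alpha(N)=H^0_2(N\otimes J_2)$.

The coefficient of index $\alpha$ is a bounded equivariant map $F_\alpha(N)\to\ell^2(\Sigma)$ with kernel $F_{\alpha^+}(N)$.
Let $G_\alpha(N)$ be the closure of its image. Then
\begin{equation}\label{sum}
\rho(N)=\sum_\alpha\dim G_\alpha(N).
\end{equation}

Let $\Sigma_\alpha\subset\Sigma$ be the set of points at which some element of $G_\alpha(M)$ is non-zero, and let $\delta_\alpha$ be its density.
As $G_\alpha(M)\subset\ell^2(\Sigma_\alpha)$, we get $\rho(M)\le\sum\delta_\alpha$.

Now let $p\in\Sigma_\alpha$ and $\beta\in\{0,\ldots,\ell-1\}^d$.
Take $u\in F_\alpha(M)$ whose coefficient of index $\alpha$ at $p$ is non-zero.
By the choice of $R$, there is $w\in H^0_2(K_X+L)$ whose first non-zero coefficient at $p$ has index $\beta$, and which vanishes to order $d\ell>|\beta|$ on $\Sigma\setminus\{p\}$.
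The product $u^\ell w$ lies in $F_{\ell\alpha+\beta}(M_\ell)$.
Its coefficient of index $\ell\alpha+\beta$ is non-zero at $p$ and zero at the other points of $\Sigma$.
Therefore
$$G_{\ell\alpha+\beta}(M_\ell)\supset\ell^2(\Sigma_\alpha).$$
The indices $\ell\alpha+\beta$ are pairwise distinct. So (\ref{sum}) gives $\rho(M_\ell)\ge\ell^d\sum\delta_\alpha$, which proves (\ref{growth}).
\end{prv}

\section{Chains of centres through a point}

\subsection{The $\Q$-ideal of a basis}

\paragraph{}
Let $Z\subset X$ be a subvariety of dimension $d\ge1$.
Take $k$ so large that $I_Z\otimes O_X(kL)$ is globally generated, that $H^0(X,kL)$ maps onto $V=H^0(Z,kL)$, and that $h=\dim V\ge2$.
For $0\ne W\subset V$, let $\fb(W)\subset O_X$ be the base ideal of the inverse image of $W$ in $H^0(X,kL)$.
It contains $I_Z$, and its zero set is strictly contained in $Z$.

To a basis $B=(\sigma_1,\ldots,\sigma_h)$ and to a complete flag $\Phi=(V^1\subset\cdots\subset V^h)$ of $V$ we attach the $\Q$-ideals
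$$\fb_B=\prod_j\fb(\mathbb C\sigma_j)^{1/kh},\qquad\fb_\Phi=\prod_j\fb(V^j)^{1/kh}.$$
Both have cost $\le1$. We say that $B$ is compatible with $\Phi$ if each $V^j$ is spanned by elements of $B$. We shall use three remarks.
\begin{itemize}
\item[(a)] If $B$ is compatible with $\Phi$, then $v(\fb_B)\ge v(\fb_\Phi)$ for all $v$.
\item[(b)] Given $B$ and $v$, there is a flag $\Phi$ with $v(\fb_\Phi)=v(\fb_B)$. It is obtained by ordering $B$ by decreasing values of $v(\fb(\mathbb C\sigma_j))$.
\item[(c)] Any two complete flags have a common compatible basis.
\end{itemize}

\begin{lem}\label{mean}
Let $u_1,\ldots,u_d$ be local coordinates at a smooth point of $Z$. Let $w$ be the monomial valuation with positive weights $\lambda_1,\ldots,\lambda_d$.
Then $V$ has a basis such that
$$\frac1h\sum_jw(\sigma_j)\ge\frac d{d+1}\,(d!\,h\,\lambda_1\cdots\lambda_d)^{1/d}-\frac12\sum_{i=1}^d\lambda_i.$$
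\end{lem}

\begin{prv}
Refine the order by weight to a monomial order, and choose a basis with distinct initial exponents $\alpha_j$. Then $w(\sigma_j)=\lambda\cdot\alpha_j$.
The cubes $\alpha_j+[0,1]^d$ form a subset of $\mathbb R_{\ge0}^d$ of volume $h$.
The mean of $\xi\mapsto\lambda\cdot\xi$ on this set is $h^{-1}\sum w(\sigma_j)+\frac12\sum\lambda_i$.
It is at least the mean on the simplex $\{\xi\ge0,\ \lambda\cdot\xi\le R\}$ of the same volume.
The latter is $dR/(d+1)$, with $R^d=d!\,h\,\lambda_1\cdots\lambda_d$.
\end{prv}

\subsection{An inequality for the costs}

\begin{prop}\label{chain}
Let $x\in X$ and $0<\theta<1$.
There are subvarieties $X=Z_0\supsetneq Z_1\supsetneq\cdots\supsetneq Z_r=\{x\}$, of dimensions $d_i$, and rational numbers $c_0,\ldots,c_{r-1}\ge0$ with the following properties.
Each $Z_i$ is a centre of cost $t_i=c_0+\cdots+c_{i-1}$, and for all $\lambda_1,\ldots,\lambda_n>0$,
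\begin{equation}\label{ineq}
\theta\sum_{i=0}^{r-1}c_i\,\frac{d_i}{d_i+1}\,\big(\lambda_1\cdots\lambda_{d_i}\;L^{d_i}\cdot Z_i\big)^{1/d_i}\le\lambda_1+\cdots+\lambda_n.
\end{equation}
\end{prop}

\begin{prv}
Fix $\theta'$ with $\max(\theta,1/2)<\theta'<1$, and $k\ge4n$ with $\theta(1+4n/k)\le\theta'$.

\medskip
{\em Construction of the chain.}
Suppose that $Z_0,\ldots,Z_i$ and $c_0,\ldots,c_{i-1}$ are constructed, with $x\in Z_i$ and $d_i\ge1$.
Choose $k_i\ge k$ as in Section 3.1, so large that $V_i=H^0(Z_i,k_iL)$ satisfies
$$d_i!\,\dim V_i\ge(\theta'k_i)^{d_i}\,L^{d_i}\cdot Z_i.$$
Let $c_i$ be the largest number such that $\prod_{j\le i}\fb_{B_j}^{c_j}$ is lc at $x$ for {\em all} bases $B_j$ of $V_j$, $0\le j\le i$.

The value $0$ is admissible by induction. The number $c_i$ is finite because some non-zero element of $V_i$ vanishes at $x$.
It is the infimum of the thresholds of an algebraic family, so it is rational and attained.
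Hence there are bases $B_0,\ldots,B_i$ and a valuation $v_{i+1}$, whose centre contains $x$, such that
\begin{equation}\label{place}
v_{i+1}\Big(\prod_{j\le i}\fb_{B_j}^{c_j}\Big)=A(v_{i+1}),\qquad v_{i+1}(\fb_{B_i})>0.
\end{equation}
Let $Z_{i+1}$ be the centre of $v_{i+1}$.
It is a centre of cost $t_{i+1}$, strictly contained in $Z_i$.
The process stops at $Z_r=\{x\}$.

\medskip
{\em Reduction to a claim.}
By homogeneity and continuity we may assume that the $\lambda_j$ are integers. Put $|\lambda|=\sum\lambda_j$.
Let $s_i$ be any rational numbers with
$$0\le s_i\le\max\Big(0,\ \theta'\frac{d_i}{d_i+1}\big(\lambda_1\cdots\lambda_{d_i}\,L^{d_i}\cdot Z_i\big)^{1/d_i}-\frac{|\lambda|}{2k}\Big).$$
We shall prove that
\begin{equation}\label{cs}
\sum c_is_i\le|\lambda|.
\end{equation}
This gives (\ref{ineq}) with $\theta'$ in place of $\theta$ and with right-hand side $|\lambda|(1+t_r/2k)$.
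Taking all $\lambda_j=1$ we find $t_r/4\le n+t_r/8$, so $t_r\le8n$.
Then (\ref{ineq}) follows from the choice of $k$.

Suppose that (\ref{cs}) fails, and put $b_i=\sum_{j\ge i}c_js_j$. Thus $b_0>|\lambda|$ and $b_r=0$.
Let $\Lambda=\lambda_1\cdots\lambda_n$. For local regular functions $u=(u_1,\ldots,u_e)$ on $X$ put
$$\fa(u)=\big(u_1^{\Lambda/\lambda_1},\ldots,u_e^{\Lambda/\lambda_e}\big),\qquad\fq(u)=\fa(u)^{1/\Lambda},$$
so that $v(\fq(u))=\min_jv(u_j)/\lambda_j$. We prove the following by induction on $i$.

\begin{quote}
$(C_i)$ Let $y$ be a smooth point of $Z_i$. Let $u=(u_1,\ldots,u_{d_i})$ be regular functions on $X$ near $y$ which restrict to coordinates on $Z_i$ centred at $y$.
Then there are flags $\Phi_j$ in $V_j$, $j<i$, such that $\prod_{j<i}\fb_{\Phi_j}^{c_j}\cdot\fq(u)^{b_i}$ is not lc at $y$.
\end{quote}

For $i=r$ the last factor is absent. By (a), $(C_r)$ then contradicts the definition of $c_{r-1}$.
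The statement $(C_0)$ holds because the monomial valuation with weights $\lambda$ has log discrepancy $|\lambda|<b_0$ and takes the value $1$ on $\fq(u)$.

\medskip
{\em The induction step at a smooth point of $Z_i$.}
Assume $(C_i)$ with $i<r$, and take $y$, $u$ and $\Phi_j$ as in that statement.
If $i\ge1$, then (\ref{place}) and (b) give flags $\Phi'_j$, $j<i$, with $v_i(\prod\fb_{\Phi'_j}^{c_j})=A(v_i)$.
By (c), choose bases $B_j$ compatible with both $\Phi_j$ and $\Phi'_j$, and put $\fd=\prod_{j<i}\fb_{B_j}^{c_j}$.
By (a), $\fd\cdot\fq(u)^{b_i}$ is not lc at $y$ and $v_i(\fd)\ge A(v_i)$.

For an integer $p\ge1$ put
$$\fr=\big(\fa(u)^p+I_{Z_i}\big)^{1/p\Lambda}.$$
By Lemma \ref{free}, $\fd\cdot\fr^{b_i}$ is not lc at $y$. This also holds for $i=0$, where $\fd$ is trivial and $I_{Z_0}=0$.

Let $w$ be the monomial valuation on $Z_i$ with weights $\lambda_1,\ldots,\lambda_{d_i}$ in the coordinates $u$.
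Let $B_i$ be the basis of $V_i$ given by Lemma \ref{mean}.
Take $p$ such that $p\Lambda\ge w(\sigma)$ for all $\sigma\in B_i$.
Near $y$, the ideal $\fb(\mathbb C\sigma)$ is contained in the sum of $I_{Z_i}$ and of the ideal generated by the monomials $u^\alpha$ of weight $\ge w(\sigma)$.
So $v(\fb(\mathbb C\sigma))\ge w(\sigma)\,v(\fr)$ for every valuation $v$ whose centre contains $y$.
Averaging over $B_i$ gives
$$v(\fb_{B_i})\ge s_i\,v(\fr).$$
Also $v(\fq(u))\ge v(\fr)$ and $b_i=c_is_i+b_{i+1}$. Hence $\fd\cdot\fb_{B_i}^{c_i}\cdot\fq(u)^{b_{i+1}}$ is not lc at $y$.
Apply (b) to a valuation which shows this. We obtain flags $\Phi_0,\ldots,\Phi_i$ such that
\begin{equation}\label{step}
\prod_{j\le i}\fb_{\Phi_j}^{c_j}\cdot\fq(u)^{b_{i+1}}\quad\mbox{is not lc at }y.
\end{equation}

\medskip
{\em Specialization to $Z_{i+1}$.}
Let $y'$ and $u'=(u'_1,\ldots,u'_{d_{i+1}})$ be as in $(C_{i+1})$, with $u'$ regular on an open set $U\ni y'$.
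The $u'_j$ are algebraically independent on $Z_{i+1}$, hence on $Z_i$.
At a general point $y$ of $Z_i\cap U$, the functions $u'-u'(y)$ are therefore the first members of a coordinate system $u$ on $Z_i$.
Since $\fa(u'-u'(y))\subset\fa(u)$, it follows from (\ref{step}) that, for suitable flags,
$$\prod_{j\le i}\fb_{\Phi_j}^{c_j}\cdot\fq(u'-u'(y))^{b_{i+1}}\quad\mbox{is not lc at }y.$$
This is a closed condition on $(y,\Phi_0,\ldots,\Phi_i)$.
Flag varieties are projective, so the set of $y\in U$ for which such flags exist is closed.
It contains a dense subset of $Z_i\cap U$, hence it contains $y'$. This is $(C_{i+1})$.
\end{prv}

\section{Proof of Theorem \ref{main}}

\subsection{The cost of a point}

\paragraph{}
We now assume the hypotheses of Theorem \ref{main}, so that $\kappa=\tau+1\le n/3$.

\begin{prop}\label{point}
Every point $x\in X$ is a centre of some cost $T$ with $T+\kappa\le4\sqrt{\kappa n}$.
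\end{prop}

\begin{prv}
We have $(d+1)^d/d!=\prod_{j\le d}(1+1/j)^j<e^d$.
So we can fix $\theta\in[0.99,1)$ such that $\theta\,(d!)^{1/d}\ge(d+1)/e$ for $1\le d\le n$.
Apply Proposition \ref{chain}, and put $T=t_r$ and
$$\rho_i=\theta\,\frac{d_i}{d_i+1}\,(L^{d_i}\cdot Z_i)^{1/d_i}.$$
Proposition \ref{degree} and the inequality $L^{d_i}\cdot Z_i\ge1$ give
\begin{equation}\label{rates}
\rho_i\ge\frac{d_i}{e\,(t_i+\kappa)},\qquad\rho_i\ge\frac{\theta\,d_i}{d_i+1}.
\end{equation}

Discard the indices with $c_i=0$ and renumber the others. In (\ref{ineq}), let the weights which no longer occur on the left tend to zero. We are left with $n\ge d_0>\cdots>d_{r-1}\ge1$ and $c_i>0$, and with
\begin{equation}\label{gm}
\sum_ic_i\rho_ig_i\le\lambda_1+\cdots+\lambda_{d_0},\qquad\mbox{where }g_i=(\lambda_1\cdots\lambda_{d_i})^{1/d_i}.
\end{equation}

Define a continuous increasing function $Q$ on $[0,T]$ by $Q(0)=0$ and
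$$Q(t)^{1/d_i}=Q(t_i)^{1/d_i}+(t-t_i)\rho_i/d_i\qquad(t_i\le t\le t_{i+1}).$$
Write $Q_i=Q(t_i)$. We claim that $Q(T)\le1$.

To see this we choose the weights, as in the classical proofs of Carleman's inequality.
Set $\lambda_j=1$ for $j\le d_{r-1}$. Then, successively for $i=r-2,\ldots,0$, set
$$\lambda_j=\mu_i:=g_{i+1}\,Q_{i+1}^{1/d_{i+1}}\qquad\mbox{for }d_{i+1}<j\le d_i.$$
We have $g_i^{d_i}=g_{i+1}^{d_{i+1}}\mu_i^{d_i-d_{i+1}}=\mu_i^{d_i}/Q_{i+1}$, that is $g_iQ_{i+1}^{1/d_i}=\mu_i$. Hence
$$\sum_ic_i\rho_ig_i=\sum_id_ig_i\big(Q_{i+1}^{1/d_i}-Q_i^{1/d_i}\big)=\sum_{i\le r-2}(d_i-d_{i+1})\mu_i+d_{r-1}\,Q(T)^{1/d_{r-1}}.$$
The right-hand side of (\ref{gm}) is $\sum_{i\le r-2}(d_i-d_{i+1})\mu_i+d_{r-1}$. The claim follows.

The function $\Psi=-\log Q$ is therefore non-negative and decreasing on $(0,T]$.
On $(t_i,t_{i+1})$ it satisfies $-\Psi'=\rho_i\,e^{\Psi/d}$, with $d=d_i$. By (\ref{rates}),
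\begin{equation}\label{ode}
-\Psi'\ge\frac{d\,e^{\Psi/d-1}}{t+\kappa},\qquad-\Psi'\ge\theta\,\frac{d+\Psi}{d+1}.
\end{equation}
Define $t_*$ by $t_*+\kappa=\sqrt{e\kappa n}$. Note that $t_*+\kappa\ge e\kappa$, as $n\ge3\kappa$. We may assume $T>t_*$.

The function $d\mapsto d\,e^{\Psi/d}$ decreases on $(0,\Psi]$.
As long as $\Psi\ge n$, the first inequality in (\ref{ode}) thus gives $(e^{1-\Psi/n})'\ge1/(t+\kappa)$.
Integrating from $0$, we find that $\Psi\le n$ when $t+\kappa=e\kappa$.

Next, $d\,e^{\Psi/d-1}\ge\Psi$ for all $d>0$. So $(t+\kappa)\Psi$ is non-increasing, and
$$\Psi(t_*)\le\frac{e\kappa n}{t_*+\kappa}=\sqrt{e\kappa n}.$$

Finally, the second inequality in (\ref{ode}) gives $-\Psi'\ge\theta$ while $\Psi\ge1$, and $-\Psi'\ge\theta/2$ always.
Since $\Psi(T)\ge0$, we get $T-t_*\le(\sqrt{e\kappa n}+1)/\theta$. Therefore
$$T+\kappa\le3.32\sqrt{\kappa n}+1.02\le4\sqrt{\kappa n},$$
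because $\kappa n\ge3$.
\end{prv}

\subsection{End of the proof of Theorem \ref{main}}

\paragraph{}
Put $a=\lfloor4\sqrt{\kappa n}\rfloor$ and $M=aL$.
Let $x\in X$, and let $T$ be as in Proposition \ref{point}.
Then $a-\tau\ge\lfloor T\rfloor+1>T$, so $M-K_X-t'L$ is ample for some $t'>T$.
Lemma \ref{tie}, applied to $Z=\{x\}$, and Lemma \ref{interp}(3) show that
\begin{equation}\label{onto}
H^0_2(M)\longrightarrow\ell^2(\pi^{-1}(x))\quad\mbox{is onto for every }x\in X.
\end{equation}

Let $x_1,\ldots,x_q$ be distinct points, and let $k_1,\ldots,k_q$ be positive integers with sum $k+1$.
By linearity and symmetry, it suffices to find a section of $K_X+mL+P$ which has a prescribed class modulo $\fm_{x_1}^{k_1}$ and vanishes to order $k_i$ at $x_i$ for $i\ge2$.

Fix $p_1$ over $x_1$. By (\ref{onto}) there is $f_1\in H^0_2(M)$ which is non-zero at $p_1$ and vanishes at the other points over $x_1$.

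Let $i\ge2$. By (\ref{onto}) and the open mapping theorem, the sections which are non-zero at no more than one point of $\pi^{-1}(x_i)$ span a dense subspace of $H^0_2(M)$.
Evaluation at $p_1$ is a non-zero continuous functional. So there is $f_i\in H^0_2(M)$, non-zero at $p_1$, which vanishes on $\pi^{-1}(x_i)$ except perhaps at one point $p_i$.

Put $N=K_X+(m-(k+1)a)L+P$. Since $m>(k+1)a$, the bundle $N-K_X$ is ample.
By Lemma \ref{interp}(1), there is $w\in H^0_2(N)$ which vanishes to order $k_i$ at $p_i$ for $i\ge2$, and such that
$$F=w\,f_1^{k_1}\cdots f_q^{k_q}$$
has the prescribed class at $p_1$.
The section $F$ of $\pi^*(K_X+mL+P)$ vanishes to order $k_1$ at the other points over $x_1$. For $i\ge2$ it vanishes to order $k_i$ at all points over $x_i$.

Now $F$ is a product of at least two bounded $L^2$ sections, so it is integrable.
Its Poincar\'e series $\sum_{\gamma\in\Gamma}\gamma^*F$ converges locally uniformly and descends to a section of $K_X+mL+P$ on $X$.
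This section has the required jets. Theorem \ref{main} is proved.

\subsection{Proof of Corollary \ref{cor}}

\paragraph{}
For (1), take $k=1$ and note that $8\sqrt{(\tau+1)n}\le n$.

The variety $X$ contains no rational curve, since such a curve would lift to $\tX$. By the cone theorem $K_X$ is nef.
Hence $A=K_X+L$ is ample and $A-K_X$ is nef. The same holds for $A=K_X$ when $K_X$ is ample.
Apply Theorem \ref{main} to $A$, with $\tau=1$ and $P=A-K_X$. It shows that $mA$ is $k$-jet ample for $m>4(k+1)\sqrt{2n}+1$.

The case $k=1$ is (2). A $k$-jet ample line bundle has Seshadri constant at least $k$ at every point, so (3) follows by letting $k\to\infty$.

\end{document}
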